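# Rank-independent density exponents and Zhou's orthogonality conjecture for GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sarnak's density hypothesis predicts that, in a natural family of $V$ cusp forms on $\mathrm{GL}(n)$, at most $V^{1-2\sigma/(n-1)+\varepsilon}$ violate the Ramanujan conjecture by $\sigma$ at a given place. We prove bounds in which the saving in the exponent does not decay with $n$. For Maass forms on $\mathrm{SL}_n(\mathbb Z)$, at a fixed prime, we obtain $V^{1-4\sigma^2+\varepsilon}$. We prove similar bounds for $\Gamma(q)$ and $\Gamma_0(q)$, including at the archimedean place, together with a large sieve inequality. We also prove Zhou's orthogonality relation for every $n$, unconditionally and with a power saving. The weighted vertical Sato–Tate law follows for every $n$.

## 1. Introduction

Fix $n\ge2$ and put
$$b=\tfrac12n(n-1),\qquad d=b+n-1,\qquad \mathfrak a=\{t\in\mathbb R^n:\textstyle\sum t_i=0\}.$$
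Let $\Gamma\subset \mathrm{SL}_n(\mathbb Z)$ be either the principal congruence subgroup $\Gamma(q)$ or the group $\Gamma_0(q)$ of matrices with last row $\equiv(0,\dots,0,*) \bmod q$. Its index $I$ is $q^{n^2-1+o(1)}$ or $q^{n-1+o(1)}$, respectively.

Let $\mathcal B$ be an orthonormal basis of Hecke–Maass cusp forms on $\Gamma\backslash \mathrm{SL}_n(\mathbb R)/\mathrm{SO}(n)$, as specified in §2. A form $\varphi\in\mathcal B$ has a spectral parameter $\mu_\varphi\in\mathfrak a_{\mathbb C}$, Satake parameters $\alpha_i(p)$ for $p\nmid q$, and Hecke eigenvalues $\lambda_\varphi(m)$. The Ramanujan conjecture asserts the vanishing of
$$\sigma_\infty(\varphi)=\max_i \operatorname{Re}\mu_{\varphi,i},\qquad \sigma_p(\varphi)=\max_i\log_p|\alpha_i(p)|.$$
Put
$$N_v(\sigma;\Gamma,T)=\#\{\varphi\in\mathcal B:\ \|\mu_\varphi\|\le T,\ \sigma_v(\varphi)\ge\sigma\}.$$
This is to be compared with the Weyl-law size $IT^d$ of the family.

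### 1.1. Density theorems

Sarnak's density hypothesis [Sa] asks for the size of the family raised to the power $1-2\sigma/(n-1)$. It has been reached or exceeded by means of the Kuznetsov formula. The table compares the known bounds for general $n$ with consequences of Theorem 1 below, omitting $\varepsilon$.

| Family | Known | This paper |
|---|---|---|
| $\mathrm{SL}_n(\mathbb Z)$, $T\to\infty$, $v=p$ | $T^{d(1-4\sigma/(n-1))}$, Assing–Jana [AJ] | $T^{d(1-4\sigma^2)}$ |
| $\Gamma(q)$, $T$ fixed, $v\nmid q$ | $I^{1-2\sigma/(n-1)}$, Assing–Blomer [AB], Assing–Blomer–Nelson [ABN] | $I^{1-2\sigma^2}$ |
| $\Gamma_0(q)$, $T$ fixed, $v\nmid q$ | $q^{n-1-4\sigma}$ for prime $q$, Blomer [B2] | $q^{n-1-4n\sigma^2+2\sigma}$ |

Blomer and Man [BM] slightly improved the second bound for prime $q$. In all these earlier results the proportion of the exponent that is saved tends to zero with $n$.

Lichtman and Pascadi [LP] gave a different method, based on Rankin–Selberg $L$-functions and refined in [PT]. For $\Gamma_0(q)$ with $q$ prime it gives $q^{(n-1)(1-2\sigma)/(2\sigma)}$, with a further gain near $\sigma=1/2$. This is nontrivial only for $\sigma>1/4$.

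Let $\kappa$ be the piecewise linear function on $[-1,\infty)$ with $\kappa(j)=j(j+1)/2$ at the integers. It is convex and nondecreasing, and $\kappa(z)\ge z(z+1)/2$. Put
$$D(z)=\begin{cases}q^{\kappa(z)},&\Gamma=\Gamma(q),\\ q^{2\kappa(z-1)/n},&\Gamma=\Gamma_0(q).\end{cases}$$

**Theorem 1.** *Let $0<\sigma<1/2$ and $z=2n\sigma$. For all $q,T\ge1$ and all primes $p\nmid q$,*
$$N_p(\sigma;\Gamma,T)\ll (qT)^\varepsilon\frac{IT^d}{D(z)\,T^{\kappa(z)}},\qquad N_\infty(\sigma;\Gamma,T)\ll (qT)^\varepsilon\frac{IT^d}{D(z)\,T^{\kappa(z-1)}}.$$
*The constants depend only on $n,\sigma,\varepsilon$ and, in the first bound, $p$.*

The last column of the table follows from $\kappa(z)\ge z(z+1)/2$. Theorem 1 improves the three known bounds in the table as soon as $\sigma$ exceeds $1/(2n-4)$, $1/(2n-2)$ and $3/(2n)$, respectively, taking $n\ge4$ in the first case. For large $n$ it improves [LP] when $\sigma<(\sqrt5-1)/4=0.309\ldots$, while [LP] is stronger above that point.

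Theorem 1 comes from the following mean value estimates and their proof. For $t\in\mathfrak a$, the *window at $t$* is the set of $\mu$ such that $\|\operatorname{Im}\mu-t\|\le1$ after a permutation of coordinates. Let $\mathcal B(t)$ be the set of $\varphi\in\mathcal B$ with $\mu_\varphi$ in this window.

**Theorem 2.** *(a) Let $\|t\|\le T$, and let $(c_m)$ be supported on the integers $m\le N$ coprime to $q$. Then*
$$\sum_{\varphi\in\mathcal B(t)}\Big|\sum_m c_m\lambda_\varphi(m)\Big|^2\ll_{n,\varepsilon}(qT)^\varepsilon\, IT^b\sum_{j=0}^n\frac{N^{j/n}}{D(j)T^{\kappa(j-1)}}\ \sum_m|c_m|^2 .$$
*(b) For $(m,q)=1$,*
$$\sum_{\|\mu_\varphi\|\le T}|\lambda_\varphi(m)|^2\ll_{n,\varepsilon}(qT)^\varepsilon\, IT^d\sum_{j=0}^n\frac{m^{j/n}}{D(j)T^{\kappa(j)}}.$$

For $\Gamma_0(q)$, fixed $T$ and $N=I^u$ with $0\le u\le2$, the constant in (a) is $I^{1+u^2/4+O(1/n)}$. Earlier large sieve inequalities in arbitrary rank are sharp either for $N\ll q$ [B2] or for $N$ at least about $I^2$ [DK, TZ, PT]. Part (a) covers the range between them.

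### 1.2. Zhou's conjecture

Now let $q=1$. For $M\in\mathbb N^{n-1}$, let $A_\varphi(M)$ be the $M$-th Fourier coefficient, normalized by $A_\varphi(1,\dots,1)=1$, and put $|M|=\prod M_i$.

Zhou [Z, Conjecture 1.1] conjectured that these coefficients are asymptotically orthonormal with respect to the weights $1/L(1,\varphi,\mathrm{Ad})$. This was known for $n=2$ [Br] and $n=3$ [B1, GK2, BBR].

Goldfeld, Stade and Woodbury [GSW1, GSW2] treated larger $n$ with special test functions. The main theorem of [GSW2] assumes the Ramanujan conjecture at infinity. For $n>5$ it also assumes a conjecture on Whittaker functions and conjectural lower bounds for Rankin–Selberg $L$-functions. Jana [J] proved a variant in which forms are ordered by conductor, and either the continuous spectrum is included or a supercuspidal component is imposed. The unweighted problem was solved by Matz and Templier [MT].

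**Theorem 3.** *Let $n\ge2$, and let $\Omega\subset\mathfrak a$ be a nonempty, bounded, open, $S_n$-invariant set with Lipschitz boundary. There are constants $c_n,C_n>0$ such that*
$$\sum_{\operatorname{Im}\mu_\varphi\in T\Omega}\frac{A_\varphi(M)\overline{A_\varphi(M')}}{L(1,\varphi,\mathrm{Ad})}=\mathbf 1_{M=M'}\,c_nT^d\int_\Omega\prod_{i<j}|t_i-t_j|\,dt+O_{\Omega,\varepsilon}\Big((|M||M'|)^{C_n}\,T^{d-2^{-n-1}+\varepsilon}\Big).$$

Approximation by step functions gives Zhou's limit relation for every weight $h(\operatorname{Im}\mu/T)$ with $h\ge0$ nonzero, symmetric, continuous and rapidly decreasing. The Laplace eigenvalue is $\frac12\|\operatorname{Im}\mu\|^2+O(1)$. So both examples singled out in [Z], the sharp eigenvalue cutoff and the heat kernel, are covered. We do not treat weights with no regularity, and our error term is weaker than the conditional one in [GSW2].

The $A_\varphi(M)$ with $|M|$ a power of $p$ are the irreducible characters of $\mathrm{SL}_n(\mathbb C)$ evaluated at the Satake class. Zhou's Stone–Weierstrass argument [Z, §8] therefore gives the following.

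**Corollary.** *For every $n$ and $p$, the Satake classes at $p$ of the Hecke–Maass cusp forms for $\mathrm{SL}_n(\mathbb Z)$, ordered by Laplace eigenvalue and weighted by $1/L(1,\varphi,\mathrm{Ad})$, are equidistributed for the Sato–Tate measure of $\mathrm{SU}(n)$.*

### 1.3. The method

Rankin–Selberg unfolding bounds the Whittaker coefficients of any linear combination $\varphi$ of cusp forms by the integral of $|\varphi|^2$ against a function that counts lattice vectors in a ball. Cusp forms are negligible on very skew lattices. On the remaining lattices we bound the counting function by the geometry of numbers. The $j$-th term in Theorem 2 comes from sublattices of rank $j$.

Cuspidality is essential here, whereas the Kuznetsov formula bounds cusp forms and generic Eisenstein series together. The Eisenstein series induced from a fixed form on $\mathrm{GL}(2)$ and varying forms on $\mathrm{GL}(n-2)$ form a family of size $T^{d-2n+2}$. An analogue of Theorem 1 including them would thus imply the Ramanujan conjecture for $\mathrm{GL}(2)$.

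Several ingredients have precedents. Venkatesh [V] used the geometry of fundamental domains to prove a large sieve for short sums. The decay of cusp forms in terms of the spectral parameter is studied in [BT]. The use of non-spherical vectors as an archimedean analogue of $\Gamma(q)$ appears in [AJ]. Kuznetsov formulae with only a diagonal term appear in [B2, J]. In §7 we remove the Eisenstein series by a sieve built on an observation of Lindenstrauss and Venkatesh [LV]: their parameters at different places satisfy a relation.

## 2. Notation and standard facts

Put $Q=qT$ and fix a small $\eta>0$. Implied constants may depend on $n$ and $\eta$. The constant in an exponent $O(\eta)$ depends only on $n$.

### 2.1. Adelic setting

Let $G=\mathrm{GL}_n$, let $U$ be the upper unipotent subgroup with its standard generic character $\psi$, and let $e=(0,\dots,0,1)$. Vectors are rows. Write
$$a(y)=\operatorname{diag}(y_1\cdots y_{n-1},\dots,y_{n-1},1),\qquad x=|\det a(y)|=\prod_i|y_i|^i,\qquad \delta(a)=\prod_{i<j}|a_i/a_j|.$$

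Let $G^1\subset G(\mathbb A)$ and $G^1_\infty\subset G(\mathbb R)$ be defined by $|\det|=1$. We extend functions on these groups by invariance under positive real scalars. Rescaling the real component identifies $G^1$ with $G^1_\infty\times G(\mathbb A_f)$. Haar measures are independent of $q$, and $G(\widehat{\mathbb Z})$ and $U(\mathbb Q)\backslash U(\mathbb A)$ have volume one. Norms are taken in $L^2(G(\mathbb Q)\backslash G^1)$.

Define $K\subset G(\widehat{\mathbb Z})$ as follows. If $\Gamma=\Gamma(q)$, it consists of the matrices $\equiv\operatorname{diag}(*,1,\dots,1)\bmod q$. If $\Gamma=\Gamma_0(q)$, it consists of the matrices with last row $\equiv(0,\dots,0,*)\bmod q$. Then $\operatorname{vol}K=1/I$, and strong approximation gives
$$G(\mathbb Q)\backslash G^1/K=\Gamma\backslash \mathrm{SL}_n(\mathbb R).$$
Put $q_0=q$ for $\Gamma(q)$ and $q_0=1$ for $\Gamma_0(q)$.

The basis $\mathcal B$ is a union of orthonormal bases of the spaces $\pi_\infty^{\mathrm{SO}(n)}\otimes\pi_f^K$, with $\pi$ cuspidal. The $\lambda_\varphi(m)$ are the coefficients of $L(s,\pi)$. Since $\pi_\infty$ is generic, it is a full spherical principal series up to a twist by $\operatorname{sgn}\det$. By unitarity and [LRS], its parameter satisfies
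$$\{-\bar\mu_i\}=\{\mu_i\},\qquad |\operatorname{Re}\mu_i|\le\tfrac12-\tfrac1{n^2+1}.\tag{2.1}$$
Also $|\alpha_i(p)|\le p^{1/2}$.

For a cusp form $\varphi$, let $W_\varphi(g)=\int_{U(\mathbb Q)\backslash U(\mathbb A)}\varphi(ug)\bar\psi(u)\,du$. For measurable $F\ge0$ on $\mathbb A^n$, Rankin–Selberg unfolding [JS, §4] gives
$$\int_{G(\mathbb Q)\backslash G^1}|\varphi(g)|^2\sum_{v\in\mathbb Q^n\setminus0}F(vg)\,dg=\int_{U(\mathbb A)\backslash G^1}|W_\varphi(g)|^2F(eg)\,dg.\tag{2.2}$$
This is an iterated Parseval identity, and $\varphi$ need not be an eigenform.

If $\pi$ contributes a form with $\|\mu\|\ll T$, its analytic conductor is $Q^{O(1)}$. Li's bound [Li] then gives
$$L^{(q)}(1+\eta,\pi\times\tilde\pi)\ll Q^\eta,\tag{2.3}$$
where the factors at the places dividing $q\infty$ are omitted.

Fix a basis of $\mathfrak{sl}_n(\mathbb R)$ and define
$$S_r(\varphi)=\sum_{\deg X\le r}T^{-\deg X}\|X\varphi\|,$$
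where $X$ runs over monomials in this basis. Suppose that $\varphi$ is a linear combination of vectors from representations with $\|\mu\|\ll T$, lying in $\mathrm{SO}(n)$-types with Casimir eigenvalue $O(T^2)$. Then
$$S_r(\varphi)\ll_r\|\varphi\|.\tag{2.4}$$
Indeed, the elliptic Laplacian $\Delta$ of $\mathrm{SL}_n(\mathbb R)$ is a combination of the two Casimir operators, so its eigenvalues on these vectors are $O(T^2)$. Nelson's estimate [N] gives $\|X\varphi\|^2\le\|X^*X\varphi\|\|\varphi\|\ll\|(1+\Delta)^{\deg X}\varphi\|\|\varphi\|$.

### 2.2. Spherical Whittaker functions

For $\mu$ satisfying (2.1), put
$$\beta(\mu)=\prod_{i<j}(1+|\mu_i-\mu_j|),\qquad Z_\mu(s)=\frac{\prod_{i,j}\Gamma_{\mathbb R}(s+\mu_i-\mu_j)}{\Gamma_{\mathbb R}(ns)},$$
where $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$. Write the spherical Whittaker function at $a(y)$, for $y\in\mathbb R_{>0}^{n-1}$, as $\delta(a(y))^{1/2}w_\mu(y)$. By Stade's formula [St] we may normalize it so that
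$$\int|w_\mu(y)|^2x^s\,d^\times y=\frac{Z_\mu(s)}{Z_\mu(1)}\qquad(\operatorname{Re}s>2\max_i\operatorname{Re}\mu_i).\tag{2.5}$$
Convergence in this range follows from positivity and Landau's lemma. By Stirling's formula, the right side is $\asymp\beta(\mu)^{s-1}$ for real $s$ with $2\max_i\operatorname{Re}\mu_i+\eta\le s\le2$.

For $t\in\mathfrak a$, the Casimir equation reads
$$\Big(-\Delta_{\mathfrak a}+8\pi^2\sum_i y_i^2\Big)w_{it}=\|t\|^2w_{it},\tag{2.6}$$
where $\Delta_{\mathfrak a}$ is the Euclidean Laplacian in the variable $\log a(y)$, projected to $\mathfrak a$.

Let $f\in C_c^\infty(\mathrm{SL}_n(\mathbb R))$ be bi-$\mathrm{SO}(n)$-invariant, with spherical transform $h$. Whittaker–Plancherel inversion [W, Ch. 15; GK1], applied to $g\mapsto\int f(a^{-1}ug)\psi(u)\,du$ with $a=a(y)$, gives
$$\int_{U(\mathbb R)}f(a^{-1}ua)\psi(u)\,du=c\,\delta(a)\int_{\mathfrak a}h(it)|w_{it}(y)|^2\,d\nu(t).\tag{2.7}$$
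Here $c=c(n)>0$ and
$$d\nu(t)=\prod_{i<j}(t_i-t_j)\tanh\frac{\pi(t_i-t_j)}2\,dt\le\beta(it)\,dt.$$

By the spherical Paley–Wiener theorem (see [DKV]), for each $t\in\mathfrak a$ there is such a function $f_t$, supported in a compact set independent of $t$, with the following properties. Its transform satisfies $|h_t(\mu)|\ge1$ for all $\mu$ in the window at $t$ that satisfy (2.1), and
$$h_t(it')\ll_r\sum_{s\in S_n}(1+\|st'-t\|)^{-r}\qquad\text{for all }r.$$
The transform of $f_t*f_t^*$ equals $|h_t|^2$ on unitary parameters. Put
$$J_t(y)=\int_{\mathfrak a}|h_t(it')|^2|w_{it'}(y)|^2d\nu(t').$$
By (2.5),
$$\int J_t(y)x^s\,d^\times y\ll T^{bs}\qquad(\|t\|\le T,\ \eta\le s\le2).\tag{2.8}$$

## 3. Counting lattice points where cusp forms live

Let $\Lambda_0^+=q^{-1}\mathbb Z^n$ for $\Gamma(q)$, and $\Lambda_0^+=\mathbb Z^{n-1}\oplus q^{-1}\mathbb Z$ for $\Gamma_0(q)$. The group $\Gamma$ preserves $\Lambda_0^+$. It contains every matrix $1+X$ with $X^2=0$ and $\Lambda_0^+X\subset\mathbb Z^n$.

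For $g\in \mathrm{SL}_n(\mathbb R)$, let $\ell_1\le\dots\le\ell_n$ and $\ell_1^+\le\dots\le\ell_n^+$ be the successive minima of $\Lambda=\mathbb Z^ng$ and $\Lambda^+=\Lambda_0^+g$. Define a function on $\Gamma\backslash\mathrm{SL}_n(\mathbb R)$ by
$$\Theta(g)=\max\Big(1,\ \max_{1\le j<n}\frac{\ell_{j+1}^+}{T\ell_j}\Big).$$
Since $\ell_j^+\le\ell_j\le q\ell_j^+$, we have
$$\ell_n/\ell_1\le(Q\Theta)^{n-1}.\tag{3.1}$$

**Lemma 4.** *There is $r=r(n,\eta)$ such that, for every smooth $K$-invariant cusp form $\varphi$ and every $\theta$ exceeding a constant depending on $n$,*
$$\int_{\Theta>\theta Q^\eta}|\varphi|^2\Theta^{n^2}\ll\theta^{-1}S_r(\varphi)^2.$$

*Proof.* Suppose that $\Theta=\Theta(g)$ is large, and choose $j$ with $\ell_{j+1}^+=T\Theta\ell_j$. Choose independent $v_1,\dots,v_j\in\Lambda$ of length at most $\ell_j$. By Mahler's transference theorem, the dual of $\Lambda^+$ contains independent functionals $v_1^*,\dots,v_{n-j}^*$ of norm $O(1/\ell_{j+1}^+)$. The integers $v_l^*(v_i)$ are $O(1/\Theta)$, so they vanish.

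The maps $X_{il}:v\mapsto v_l^*(v)v_i$ therefore satisfy
$$X_{il}X_{i'l'}=0,\qquad \Lambda^+X_{il}\subset\Lambda,\qquad\|X_{il}\|\ll(T\Theta)^{-1}.$$
Thus $g(1+X_{il})g^{-1}\in\Gamma$. These elements generate a lattice in the unipotent radical of a rational maximal parabolic subgroup. Hence the function
$$(u_{il})\longmapsto\varphi\Big(g\big(1+\textstyle\sum u_{il}X_{il}\big)\Big)$$
is $1$-periodic in each variable, and has mean zero by cuspidality. Such a function is bounded by a constant times the supremum of its partial derivatives of any fixed order $r'$. So
$$|\varphi(g)|\ll_{r'}(T\Theta)^{-r'}\max_{\deg X=r'}\ \sup_{g_1}|X\varphi(gg_1)|,$$
with $g_1$ in a fixed compact set.

The number of $\gamma\in\Gamma$ with $g^{-1}\gamma g$ in a fixed compact set is $O((\ell_n/\ell_1)^{n^2})$. Indeed, such an element is determined by the images of $n$ independent lattice vectors of length at most $\ell_n$. The local Sobolev inequality and (3.1) now give
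$$|\varphi(g)|\ll_{r'}\Theta^{-r'}(Q\Theta)^{C}S_{r'+n^2}(\varphi),$$
where $C$ depends only on $n$. Take $r'$ large in terms of $\eta$ and integrate. The total volume is $O(1)$. ∎

Define
$$\Xi(R)=\sum_{j=0}^n\frac{(q_0T)^{bj/n}}{D(j)T^{\kappa(j-1)}}R^j.\tag{3.2}$$
Explicitly, the coefficient of $R^j$ is $q^{-j}(qT)^{j(n-j)/2}$ for $\Gamma(q)$, and $q^{-j(j-1)/n}T^{j(n-j)/2}$ for $\Gamma_0(q)$.

**Lemma 5.** *For every ball $B\subset\mathbb R^n$ of radius $R$, with any centre,*
$$\#\{v\in\mathbb Z^n\cap eK:\ vg\in B\}\ll\Theta(g)^{n^2}\,\Xi(R).$$

*Proof.* The vectors $vg$ lie in a translate of the lattice $\Lambda'=qq_0\Lambda^+$. Its covolume is $q^n$ for $\Gamma(q)$ and $q^{n-1}$ for $\Gamma_0(q)$. If $\ell_i'$ are its successive minima, the count is
$$\ll\prod_i(1+R/\ell_i')\ll\sum_{j=0}^n\frac{R^j}{\ell_1'\cdots\ell_j'}.$$
We use the identity
$$\ell_1'\cdots\ell_j'=(\ell_1'\cdots\ell_n')^{j/n}\prod_{i=1}^{n-1}(\ell_{i+1}'/\ell_i')^{-e_{ij}},\qquad e_{ij}=\min(i,j)-\frac{ij}n.$$
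Here $0\le e_{ij}\le j(n-j)/n$ and $\sum_ie_{ij}=j(n-j)/2$. By Minkowski's second theorem, $\ell_1'\cdots\ell_n'\asymp\operatorname{covol}\Lambda'$. Put $\rho_i=\ell_i/\ell_i^+\ge1$. Then
$$\ell_{i+1}'/\ell_i'=\ell_{i+1}^+/\ell_i^+\le T\Theta\rho_i.$$

For $\Gamma(q)$ we have $\rho_i=q$, so
$$\ell_1'\cdots\ell_j'\gg q^j(qT\Theta)^{-j(n-j)/2}.$$
For $\Gamma_0(q)$ we have $\prod_i\rho_i\asymp[\Lambda^+:\Lambda]=q$, so
$$\ell_1'\cdots\ell_j'\gg q^{j(n-1)/n-j(n-j)/n}(T\Theta)^{-j(n-j)/2}=q^{j(j-1)/n}(T\Theta)^{-j(n-j)/2}.$$
Both cases give the claim. ∎

Apply (2.2) with $F=\mathbf 1_B\otimes\mathbf 1_{eK}$. Lemmas 4 and 5 give our basic inequality, valid for every smooth $K$-invariant cusp form:
$$\int_{U(\mathbb A)\backslash G^1}|W_\varphi(g)|^2\,\mathbf 1_{B\times eK}(eg)\,dg\ll Q^{O(\eta)}\,\Xi(R)\,S_r(\varphi)^2.\tag{3.3}$$

## 4. Harmonic weights

From here through §6, $a=a(y)=a_\infty a_q$ has components only at the places dividing $q\infty$, with $y_{i,\infty}>0$ and $y_{i,p}\in p^{\mathbb Z}$. Accordingly $x=x_\infty x_q$. The element $k=k_\infty k_q$ ranges over
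$$K^\flat=\mathrm O(n)\times\Big\{k_q\in\prod_{p\mid q}G(\mathbb Z_p):\ ek_q\in eK\Big\}.$$
Write
$$\int^\flat\Phi=\iint\Phi(ak)\,\delta(a)^{-1}\,dk\,d^\times y.$$
Here $dk$ is Haar measure normalized to give $K^\flat$ mass one, and $d^\times y$ is counting measure at the finite places.

For these $k_q$ we have
$$U(\mathbb A_f)\cap k_qKk_q^{-1}=U(q_0\widehat{\mathbb Z}),\tag{4.1}$$
the group of unipotent matrices with off-diagonal entries in $q_0\widehat{\mathbb Z}$. For $\Gamma_0(q)$ this holds because $k_q\in K$. For $\Gamma(q)$ it holds because $K\cap\mathrm{SL}_n(\widehat{\mathbb Z})$ is normal in $G(\widehat{\mathbb Z})$.

Consequently $W_\varphi(ak)=0$ unless $q_0y_{i,p}\in\mathbb Z_p$ for all $i$ and all $p\mid q$. We restrict $a_q$ to this range. Summing geometric series gives
$$\sum_{a_q}x_q^s\ll q^\eta q_0^{bs}\qquad(s\ge\eta).\tag{4.2}$$

Define
$$\omega_\varphi=\int^\flat|W_\varphi|^2x^{1+\eta}.$$

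**Lemma 6.** *Let $\varphi$ be a $K$-invariant unit vector satisfying (2.4), in a cuspidal representation $\pi$ as in §2.1 with $\|\mu\|\ll T$. Then $\omega_\varphi\gg Q^{-O(\eta)}$.*

*Proof.* Let $n_0$ be the number of residue classes in $eK\bmod q$. In (2.2), take $F_\infty(v)=\|v\|^{-n(1+\eta)}$, and let $F_f$ be the indicator function of the union of these classes in $\widehat{\mathbb Z}^n$.

On the right side of (2.2), the unramified computation [JS] gives $L_p(1+\eta,\pi\times\tilde\pi)$ at each $p\nmid q$. At the other places use the Iwasawa decomposition. There are $\asymp q^n$ primitive vectors modulo $q$, so $K^\flat$ has Haar volume $\asymp n_0q^{-n}$. The right side is therefore
$$\asymp n_0q^{-n}L^{(q)}(1+\eta,\pi\times\tilde\pi)\,\omega_\varphi.$$

By Lemma 4, at least half of the mass of $|\varphi|^2$ lies in a region $\Theta\ll Q$. There $\ell_n\ll Q^{2n-2}$ by (3.1). Take $R=CQ^{2n}$ with $C$ large. Every coset of $q\Lambda$ then contains $\gg(R/q)^n$ nonzero vectors of length at most $R$. So the left side of (2.2) is $\gg n_0q^{-n}R^{-n\eta}$. Comparing the two sides and using (2.3) proves the lemma. ∎

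We next specialize (3.3). For $(m,q)=1$, let $t_m\in G(\mathbb A_f)$ be $\operatorname{diag}(m,1,\dots,1)$ at the primes not dividing $q$, and the identity at the other primes. Fix $a_q$ and $k_q$, and put
$$W_\varphi^m(g)=\delta(t_m)^{-1/2}W_\varphi(g\,a_qk_qt_m),\qquad g\in G_\infty^1.$$
If $\varphi$ lies in an irreducible representation, Shintani's formula gives $W_\varphi^m=\lambda_\varphi(m)W_\varphi^1$.

**Lemma 7.** *Let $\mathcal U\subset G^1_\infty$ be measurable and left $U(\mathbb R)$-invariant, and let $\mathcal M$ be a set of positive integers coprime to $q$. Suppose that all the vectors $(m/x_q)^{1/n}eg$, for $m\in\mathcal M$ and $g\in\mathcal U$, lie in one ball of radius $R$. Then every smooth $K$-invariant cusp form satisfies*
$$\sum_{m\in\mathcal M}\int_{U(\mathbb R)\backslash\mathcal U}|W_\varphi^m|^2\ll Q^{O(\eta)}\,Iq_0^{-b}\,\delta(a_q)\,\Xi(R)\,S_r(\varphi)^2.$$

*Proof.* The double cosets $U(\mathbb A_f)a_qk_qt_mK$ are disjoint for distinct $m$. By (4.1), their volumes in $U(\mathbb A_f)\backslash G(\mathbb A_f)$ are $I^{-1}q_0^b\delta(a_q)^{-1}\delta(t_m)^{-1}$. Their last rows lie in $eK$. Their determinants have absolute value $x_q/m$, so passing to $G^1$ multiplies the real component by $(m/x_q)^{1/n}$. Now restrict the integral in (3.3) to the products of $\mathcal U$ with these double cosets. ∎

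## 5. Proof of Theorem 2

Fix $a$ and $k$. Let $g_0\in G_\infty^1$ be the positive scalar multiple of $a_\infty k_\infty$. Then $\|eg_0\|=x_\infty^{-1/n}$.

### Part (a)

For $\varphi$ in the span of $\mathcal B(t)$, consider the linear functional
$$\mathcal L(\varphi)=\sum_mc_m\int_{\mathrm{SL}_n(\mathbb R)}W_\varphi^m(g_0g)f_t(g)\,dg.$$
On a basis element it takes the value
$$\mathcal L(\varphi)=h_t(\mu_\varphi)\,W_\varphi(ak)\sum_mc_m\lambda_\varphi(m).$$

Extend $f_t$ by zero to $G_\infty^1$. Each integral in $\mathcal L$ is then the integral over $U(\mathbb R)\backslash G_\infty^1$ of $W_\varphi^m$ against the kernel
$$g\longmapsto\int_{U(\mathbb R)}f_t(g_0^{-1}ug)\psi(u)\,du.$$
The squared $L^2$-norm of this kernel is
$$\int_{U(\mathbb R)}(f_t*f_t^*)(g_0^{-1}ug_0)\psi(u)\,du=c\,\delta(a_\infty)J_t(y_\infty).$$
Here we used (2.7) and the invariance of $f_t*f_t^*$ under conjugation by $\mathrm O(n)$.

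The kernel is supported on $\mathcal U=U(\mathbb R)g_0\operatorname{supp}f_t$, where $\|eg\|\ll x_\infty^{-1/n}$. So Lemma 7 applies with $R\ll(N/x)^{1/n}$. Together with Cauchy–Schwarz and (2.4), it bounds the norm of $\mathcal L$. Since $\|\mathcal L\|^2=\sum_{\varphi\in\mathcal B(t)}|\mathcal L(\varphi)|^2$, we obtain
$$\sum_{\varphi\in\mathcal B(t)}\Big|\sum_mc_m\lambda_\varphi(m)\Big|^2|W_\varphi(ak)|^2\ll Q^{O(\eta)}Iq_0^{-b}\,\delta(a)J_t(y_\infty)\,\Xi\big((N/x)^{1/n}\big)\sum_m|c_m|^2.\tag{5.1}$$

Multiply by $x^{1+\eta}$ and apply $\int^\flat$. For the $j$-th term of $\Xi$, use (2.8) and (4.2) with $s=1+\eta-j/n$. The integral contributes $Q^{O(\eta)}(q_0T)^{b(1-j/n)}$. By (3.2),
$$\sum_{\varphi\in\mathcal B(t)}\omega_\varphi\Big|\sum_mc_m\lambda_\varphi(m)\Big|^2\ll Q^{O(\eta)}IT^b\sum_{j=0}^n\frac{N^{j/n}}{D(j)T^{\kappa(j-1)}}\sum_m|c_m|^2.\tag{5.2}$$
Lemma 6 removes the weights. This proves (a).

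### Part (b)

Write each $\varphi\in\mathcal B$ with $\|\mu_\varphi\|\le T$ as $v_\infty\otimes v_f$. Replace $v_\infty$ by an orthonormal basis of the $\mathrm{SO}(n)$-types of $\pi_\infty$ with Casimir eigenvalue at most $T^2$.

The restriction of $\pi_\infty$ to $\mathrm{SO}(n)$ is $L^2(\{\pm1\}^{n-1}\backslash\mathrm{SO}(n))$. By Weyl's law on this $b$-dimensional compact manifold, each $\varphi$ is replaced by $\asymp T^b$ vectors, all with the same Hecke eigenvalues. Call the resulting orthonormal set $\mathcal B'$. Its span satisfies (2.4).

Let $\mathcal O$ be the ball of radius $1/T$ about the identity of $\mathrm{SL}_n(\mathbb R)$. The rescaled Sobolev inequality gives
$$|W_\varphi^m(g_0)|^2\ll T^{n^2-1}\sum_{\deg X\le n^2}T^{-2\deg X}\int_{g_0\mathcal O}|W_{X\varphi}^m|^2.$$
The fibres of the map $g_0\mathcal O\to U(\mathbb R)\backslash G_\infty^1$ have measure $O(\delta(a_\infty)T^{-b})$. On $\mathcal U=U(\mathbb R)g_0\mathcal O$, the vector $eg$ stays within $O(x_\infty^{-1/n}/T)$ of $eg_0$. Apply Lemma 7 with $\mathcal M=\{m\}$. Since $n^2-1-b=d$, we get
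$$|W_\varphi^m(g_0)|^2\ll Q^{O(\eta)}Iq_0^{-b}T^d\,\delta(a)\,\Xi\big(T^{-1}(m/x)^{1/n}\big)\,S_{r+n^2}(\varphi)^2.$$

For $X=\operatorname{Ad}(k_\infty^{-1})E_{i,i+1}$ we have $|W_{X\varphi}^m(g_0)|=2\pi y_{i,\infty}|W_\varphi^m(g_0)|$. Apply the last bound also to $(X/T)^{n^2}\varphi$, for each $i$. Using (2.4) and duality as in part (a), we find
$$\sum_{\varphi\in\mathcal B'}|\lambda_\varphi(m)|^2|W_\varphi(ak)|^2\ll Q^{O(\eta)}Iq_0^{-b}T^d\,\delta(a)\,\frac{\Xi\big(T^{-1}(m/x)^{1/n}\big)}{(1+\max_iy_{i,\infty}/T)^{2n^2}}.$$

Multiply by $x^{1+\eta}$ and apply $\int^\flat$. In place of (2.8), use
$$\int x_\infty^s\,(1+\max_iy_{i,\infty}/T)^{-2n^2}\,d^\times y_\infty\ll T^{bs}\qquad(\eta\le s\le2).$$
Since $\kappa(j-1)+j=\kappa(j)$, the result is
$$\sum_{\varphi\in\mathcal B'}\omega_\varphi|\lambda_\varphi(m)|^2\ll Q^{O(\eta)}IT^{d+b}\sum_{j=0}^n\frac{m^{j/n}}{D(j)T^{\kappa(j)}}.$$
Apply Lemma 6 and divide by the multiplicity $\asymp T^b$. ∎

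## 6. Proof of Theorem 1

### 6.1. Choice of length

Let $\Phi(u)$ be either $\log(D(u)T^{\kappa(u)})$ or $\log(D(u)T^{\kappa(u-1)})$. On $[0,n]$ it is convex, nondecreasing and linear between consecutive integers. Put $j_0=\lfloor z\rfloor$ and
$$N^{1/n}=\exp\big(\Phi(j_0+1)-\Phi(j_0)\big).$$
Then $1\le N\le Q^{O(1)}$. The concave function $\frac un\log N-\Phi(u)$ is maximal on $[j_0,j_0+1]$, which contains $z$. Hence
$$\sum_{j=0}^nN^{j/n}e^{-\Phi(j)}\ll N^{2\sigma}e^{-\Phi(z)}.\tag{6.1}$$

### 6.2. Finite places

Suppose that $|\alpha_1(p)|\ge p^\sigma$. Comparing coefficients in
$$\prod_{i=2}^n(1-\alpha_i(p)X)\sum_{l\ge0}\lambda_\varphi(p^l)X^l=(1-\alpha_1(p)X)^{-1}$$
gives, as in [B2],
$$p^{l\sigma}\ll_p\sum_{0\le i\le\min(l,n-1)}|\lambda_\varphi(p^{l-i})|.$$
Choose $p^l\asymp_pN$, square, and sum over the exceptional forms. Theorem 2(b) and (6.1) give the bound for $N_p$.

### 6.3. The infinite place

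Put $\Psi(u)=\min(u,1/u)^2$.

**Lemma 8.** *Let $\mu$ satisfy (2.1), lie in the window at $t$, and have $\max_i\operatorname{Re}\mu_i\ge\sigma$. Put $\beta=\beta(it)$. If $N$ exceeds a constant depending on $n$ and $\sigma$, then*
$$\int|w_\mu(y)|^2\,\Psi(Nx/\beta)\,d^\times y\gg_\sigma N^{2\sigma}/\beta.$$

*Proof.* Note that $\beta\asymp\beta(\mu)$. Let $\sigma'=\max_i\operatorname{Re}\mu_i$. By (2.1), one of the $n^2$ differences $\xi=\mu_i-\mu_j$ equals $-2\sigma'$. Let $\prod'$ denote the product over the other $n^2-1$ differences. Define
$$\widetilde V(s)=e^{s^2}\prod\nolimits'\frac{s+\xi}{1+|\xi|},\qquad V(u)=\frac1{2\pi i}\int_{(1)}\widetilde V(s)u^s\,ds.$$
Shifting to $\operatorname{Re}s=\pm2$ shows that $V\ll\Psi$, uniformly in $\mu$. By (2.5),
$$\int|w_\mu|^2V(Nx/\beta)\,d^\times y=\frac1{2\pi i}\int_{(1)}(N/\beta)^s\,\widetilde V(s)\frac{Z_\mu(s)}{Z_\mu(1)}\,ds.$$
Moreover,
$$\widetilde V(s)Z_\mu(s)=e^{s^2}\frac{\Gamma_{\mathbb R}(s-2\sigma')}{\Gamma_{\mathbb R}(ns)}\prod\nolimits'\frac{2\pi\,\Gamma_{\mathbb R}(s+2+\xi)}{1+|\xi|}.$$

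Shift to $\operatorname{Re}s=-1/2$. The only pole crossed is the simple pole at $s=2\sigma'$. By Stirling's formula and (2.1), the residue has absolute value
$$\asymp_\sigma(N/\beta)^{2\sigma'}\beta^{2\sigma'-1}=N^{2\sigma'}/\beta.$$
The remaining integral is $O((N/\beta)^{-1/2}\beta^{-3/2})=O(N^{-1/2}/\beta)$, since $e^{s^2}$ absorbs the growth in $\operatorname{Im}s$. The residue dominates for large $N$. ∎

Fix $t$ with $\|t\|\le T$, so that $\beta\ll T^b$. Take (5.1) with the single term $m=1$ and length $1$. Multiply it by
$$x_q^{1+\eta}\,\beta^{1+\eta}\,\Psi(Nx_\infty/\beta)$$
and apply $\int^\flat$.

On the left, $|W_\varphi(ak)|^2$ is $\delta(a_\infty)|w_{\mu_\varphi}(y_\infty)|^2$ times a function of $a_qk_q$. The archimedean integral in $\omega_\varphi$ is $\asymp\beta^\eta$ by (2.5). By Lemma 8, each form with $\sigma_\infty(\varphi)\ge\sigma$ therefore contributes $\gg N^{2\sigma}\omega_\varphi$.

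On the right, use $\Psi(u)\le u^{j/n+\eta}$ in the $j$-th term of $\Xi$. By (2.8) with $s=\eta$, the archimedean integral is
$$\ll N^{j/n+\eta}\beta^{1-j/n}T^{b\eta}\ll N^{j/n+\eta}\,T^{b(1-j/n+\eta)}.$$
The sum over $a_q$ is the same as in §5. With Lemma 6 we obtain
$$N^{2\sigma}\,\#\{\varphi\in\mathcal B(t):\sigma_\infty(\varphi)\ge\sigma\}\ll(QN)^{O(\eta)}IT^b\sum_{j=0}^n\frac{N^{j/n}}{D(j)T^{\kappa(j-1)}}.$$
Take $N$ to be a large constant times the value in §6.1, and sum over $O(T^{n-1})$ windows. This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 3

Let $q=1$ and let $T$ be large. Put $Y=T^{1/2}$ and $\gamma_0=2^{-n-1}$.

### 7.1. An exact formula

Write the spectral decomposition of $L^2(\mathrm{SL}_n(\mathbb Z)\backslash\mathrm{SL}_n(\mathbb R)/\mathrm{SO}(n))$ as an integral $\int d\varpi$ over Hecke eigenfunctions $\varphi_\varpi$. Put $\psi_M(u)=\psi(a(M)ua(M)^{-1})$. Uniqueness of Whittaker models and Shintani's formula give
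$$\int_{U(\mathbb Z)\backslash U(\mathbb R)}\varphi_\varpi\big(ua(y/M)\big)\bar\psi_M(u)\,du=\rho_\varpi\,A_\varpi(M)\,\delta\big(a(y/M)\big)^{1/2}\,w_{\mu_\varpi}(y).\tag{7.1}$$
Here $y/M=(y_i/M_i)_i$. The coefficient $A_\varpi(M)$ is the product over $p$ of the Schur polynomials $s_\lambda(\alpha(p))$, where $\lambda_i-\lambda_{i+1}=v_p(M_i)$ and $\lambda_n=0$. Reversing the order of the $M_i$, as in [Z], does not affect the theorem.

Only cusp forms and Eisenstein series induced from cuspidal data can have $\rho_\varpi\ne0$, and we restrict to these. They satisfy (2.1) and $|\alpha_i(p)|\le p^{1/2}$. In particular
$$|A_\varpi(M)|\le|M|^{O(1)}.\tag{7.2}$$

For a unit cusp form, taking the residue at $s=1$ of the Rankin–Selberg integral and using (2.5) shows that $|\rho_\varphi|^2L(1,\varphi,\mathrm{Ad})$ is a constant depending only on $n$. Let $d\mathfrak m$ be the constant multiple of $|\rho_\varpi|^2d\varpi$ that gives each cusp form the mass $1/L(1,\varphi,\mathrm{Ad})$.

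By (2.5) we have $\omega_\varphi\gg|\rho_\varphi|^2$. So (5.2) with $N=1$ gives
$$\sum_{\varphi\in\mathcal B(t)}\frac1{L(1,\varphi,\mathrm{Ad})}\ll T^{b+\varepsilon}\qquad(\|t\|\ll T).\tag{7.3}$$
This holds for every window, including those meeting the walls.

By (2.5), $|w_\mu(y)|^2x\,d^\times y$ is a probability measure. Let $P(\mu)\in[0,1]$ be the probability that $y_i\ge Y$ for all $i$.

**Lemma 9.** *Let $f$ and $h$ be as in (2.7), with $f$ supported in a fixed compact set. There is a constant $C$ such that, whenever all $M_i,M_i'\le Y/C$,*
$$\int h(\mu_\varpi)A_\varpi(M)\overline{A_\varpi(M')}\,P(\mu_\varpi)\,d\mathfrak m=\mathbf 1_{M=M'}\,c_n\int_{\mathfrak a}h(it)P(it)\,d\nu(t).\tag{7.4}$$

*Proof.* Fix $y$ with all $y_i\ge Y$, and put $a=a(y/M)$ and $a'=a(y/M')$. Consider the kernel
$$\sum_{\gamma\in\mathrm{SL}_n(\mathbb Z)}f(a^{-1}u^{-1}\gamma u'a'),$$
with $u,u'$ in a fixed bounded fundamental domain for $U(\mathbb Z)\backslash U(\mathbb R)$.

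We claim that only upper triangular $\gamma$ contribute. Consecutive diagonal entries of $a$, and of $a'$, have ratio at least $C$. The $i$-th row of $ua$ has length $\asymp a_i$. If the first nonzero coordinate of $v\in\mathbb Z^n$ is the $i$-th, then $\|vua\|\ge a_i$. So the successive minima of $\mathbb Z^nua$ are $\asymp a_n,\dots,a_1$. The same statements hold for $u'a'$.

If $\gamma$ contributes, then $\gamma u'a'=uag_1$ with $g_1$ in a fixed compact set. Hence $a_i\asymp a_i'$, and the $i$-th row of $\gamma u'a'$ has length $O(a_i')$. For large $C$ this is less than $a_{i-1}'$. The first $i-1$ entries of the $i$-th row of $\gamma$ must then vanish, which proves the claim.

Integrate the kernel against $\bar\psi_M(u)\psi_{M'}(u')$. Write $\gamma$ as a diagonal sign matrix $(\epsilon_i)$ times an element of $U(\mathbb Z)$, and unfold. Orthogonality of characters forces $M_i=\epsilon_i\epsilon_{i+1}M_i'$ for all $i$. Thus $M=M'$ and the sign matrix is scalar. The result is a constant times
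$$\mathbf 1_{M=M'}\int_{U(\mathbb R)}f(a^{-1}ua)\psi_M(u)\,du.$$

Evaluate this by (2.7), after conjugating $u$ by $a(M)$. On the other hand, insert (7.1) into the spectral expansion of the kernel, which converges absolutely and locally uniformly. The powers of $\delta$ cancel, leaving
$$\int h(\mu_\varpi)A_\varpi(M)\overline{A_\varpi(M')}\,|w_{\mu_\varpi}(y)|^2\,d\mathfrak m=\mathbf 1_{M=M'}\,c_n\int h(it)|w_{it}(y)|^2\,d\nu(t).$$

Now integrate against $x\,d^\times y$ over $y_i\ge Y$. For $f=f_t*f_t^*$ and $M=M'$ the integrands are nonnegative, so the interchange is justified. This case bounds the integral of $|A_\varpi(M)|^2P\,d\mathfrak m$ over the window at $t$ by $O((1+\|t\|)^b)$. That bound and the rapid decay of $h$ justify the interchange in general. ∎

Taking $f=f_t*f_t^*$ in (7.4) gives, for coefficients $c_M$ supported on $\max_i M_i\le Y/C$,
$$\int_{\text{window at }t}\Big|\sum_Mc_MA_\varpi(M)\Big|^2P\,d\mathfrak m\ll(1+\|t\|)^b\sum_M|c_M|^2.\tag{7.5}$$

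### 7.2. Sieving out the Eisenstein series

**Lemma 10.** *In a window with $\|t\|\ll T$, the Eisenstein series have total mass $O(T^{b-2^{-n}+\varepsilon})$ for the measure $P\,d\mathfrak m$.*

*Proof.* Let $E$ run over the nonempty proper subsets of $\{1,\dots,n\}$, and put $\alpha_E=\prod_{i\in E}\alpha_i$. On the torus $\prod\alpha_i=1$, expand in Schur polynomials:
$$\mathcal G(\alpha,\zeta):=\prod_E\big(2-\zeta\alpha_E-\zeta^{-1}\alpha_E^{-1}\big)=\sum_\lambda g_\lambda(\zeta)s_\lambda(\alpha).$$
The sum is finite and the $g_\lambda$ are Laurent polynomials. Exactly $2^{n-1}$ subsets contain precisely one of two given indices. So every $\lambda$ that occurs has $\lambda_1-\lambda_n\le2^{n-1}$.

For $|\zeta|=1$, the function $\mathcal G(\cdot,\zeta)$ is nonnegative and not identically zero on the compact torus. Its average over $\mathrm{SU}(n)$ is $g_0(\zeta)$. By compactness, $g_0(\zeta)\gg1$ on $|\zeta|=1$.

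Let $\varpi$ be an Eisenstein series in the window. Its first inducing representation is unramified at all primes, so it has central character $|\cdot|^{i\tau_\varpi}$ for some real $\tau_\varpi$. At every prime $p$, the Satake parameters of that representation have product $p^{-i\tau_\varpi}$. Therefore
$$\mathcal G(\alpha(p),p^{i\tau_\varpi})=0\qquad\text{for all }p.\tag{7.6}$$
At infinity, $i\tau_\varpi$ is the sum of some of the coordinates of $\mu_\varpi$. So $\tau_\varpi$ lies in one of the intervals $\mathcal I_E=\sum_{i\in E}t_i+[-n,n]$.

Put $H=(Y/C)^{2^{1-n}}\asymp T^{2^{-n}}$, and let $\pi(H)$ count the primes up to $H$. For any $\varpi$, define
$$R_\varpi(\tau)=\sum_{p\le H}\ \sum_{\lambda\ne0}g_\lambda(p^{i\tau})\,s_\lambda(\alpha(p)).$$
For an Eisenstein series, (7.6) gives $R_\varpi(\tau_\varpi)=-\sum_{p\le H}g_0(p^{i\tau_\varpi})$. The one-dimensional Sobolev inequality then yields
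$$\pi(H)^2\ll\sum_E\int_{\mathcal I_E}\big(|R_\varpi(\tau)|^2+|R_\varpi'(\tau)|^2\big)\,d\tau.$$

For fixed $\tau$, both $R_\varpi(\tau)$ and $R_\varpi'(\tau)$ are linear combinations of $O(\pi(H))$ distinct $A_\varpi(M)$ with $M_i\le Y/C$. Their coefficients are $O(\log H)$ and do not depend on $\varpi$. Integrate over the Eisenstein series in the window and apply (7.5). Their mass is $O(T^b\log^2H/\pi(H))$, as claimed. ∎

### 7.3. Removing the factor $P$

**Lemma 11.** *Let $\mu$ satisfy (2.1), with $\|\mu\|\ll T$ and $|\operatorname{Im}(\mu_i-\mu_j)|\ge T^{1-\gamma_0}$ for all $i\ne j$. Then $1-P(\mu)\ll T^{-\gamma_0}$.*

*Proof.* The imaginary parts are distinct, so (2.1) forces $\mu=it$ with $t\in\mathfrak a$. Multiply (2.6) by $\chi^2\bar w_{it}$, with $\chi$ real, smooth and compactly supported, and integrate by parts. This gives
$$8\pi^2\int\sum_iy_i^2\,\chi^2|w_{it}|^2\,d^\times y\le\int\big(\|t\|^2\chi^2+|\nabla\chi|^2\big)|w_{it}|^2\,d^\times y.$$
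Let $\chi$ be $x^{1/2}$ times cutoffs that increase to $1$ and have bounded gradient. We find that $\sum y_i^2$ has expectation $O(T^2)$. So the event $\max_i y_i>T^{1+\gamma_0}$ has probability $O(T^{-2\gamma_0})$.

Outside this event, $\min_i y_i<Y$ implies $x\le T^{b(1+\gamma_0)-1/2}$. By (2.5) with $s=1/2$, the expectation of $x^{-1/2}$ is
$$\asymp\beta(\mu)^{-1/2}\le T^{-b(1-\gamma_0)/2}.$$
By Markov's inequality, the remaining probability is $O(T^{b\gamma_0-1/4})$. Finally $b\gamma_0-1/4\le-\gamma_0$, because $b+1\le2^{n-1}$. ∎

The parameters with $\|\mu\|\ll T$ not covered by Lemma 11 lie in $O(T^{n-1-\gamma_0})$ windows. Hence (7.3) and Lemma 11 give
$$\sum_{\operatorname{Im}\mu_\varphi\in T\Omega}\frac{1-P(\mu_\varphi)}{L(1,\varphi,\mathrm{Ad})}+\int_{T\Omega}(1-P(it))\,d\nu(t)\ll T^{d-\gamma_0+\varepsilon}.\tag{7.7}$$

### 7.4. Conclusion

If some $M_i$ or $M_i'$ exceeds $Y/C$, the theorem follows from (7.2) and (7.3) on enlarging $C_n$. So we may assume that Lemma 9 applies.

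Fix a symmetric Paley–Wiener function $h^\circ$ with $\int_{\mathfrak a}h^\circ(it)\,dt=1$, and put
$$h(\mu)=\int_{T\Omega}h^\circ(\mu-it)\,dt.$$
This is the spherical transform of a function supported in a compact set independent of $T$. A contour shift shows that $\int_{\mathfrak a}h^\circ(\mu-it)\,dt=1$ for complex $\mu$ as well. For bounded $\operatorname{Re}\mu$ we therefore have
$$h(\mu)=\mathbf 1_{T\Omega}(\operatorname{Im}\mu)+O_r\big((1+\operatorname{dist}(\operatorname{Im}\mu,T\partial\Omega))^{-r}\big).$$

Insert this in (7.4). By (7.5), Cauchy–Schwarz and the Lipschitz condition on $\partial\Omega$, replacing $h$ by the indicator function changes each side by $O(T^{b+n-2})=O(T^{d-1})$.

Next discard the Eisenstein series, using Lemma 10 on $O(T^{n-1})$ windows. Then replace $P$ by $1$ on both sides, using (7.7). By (7.2), these two steps cost $O((|M||M'|)^{O(1)}T^{d-\gamma_0+\varepsilon})$. Finally,
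$$\nu(T\Omega)=T^d\int_\Omega\prod_{i<j}|t_i-t_j|\,dt+O(T^{d-1}).$$
This proves Theorem 3. ∎

## References

[AB] E. Assing, V. Blomer, *The density conjecture for principal congruence subgroups*, Duke Math. J. 173 (2024).

[ABN] E. Assing, V. Blomer, P. Nelson, *Local analysis of the Kuznetsov formula and the density conjecture*, arXiv:2404.05561.

[AJ] E. Assing, S. Jana, *On the spectral aspect density hypothesis and application*, arXiv:2504.12150.

[B1] V. Blomer, *Applications of the Kuznetsov formula on GL(3)*, Invent. Math. 194 (2013).

[B2] V. Blomer, *Density theorems for GL(n)*, Invent. Math. 232 (2023).

[BBR] V. Blomer, J. Buttcane, N. Raulf, *A Sato–Tate law for GL(3)*, Comment. Math. Helv. 89 (2014).

[BM] V. Blomer, S. H. Man, *Bounds for Kloosterman sums on GL(n)*, arXiv:2208.01295.

[Br] R. Bruggeman, *Fourier coefficients of cusp forms*, Invent. Math. 45 (1978).

[BT] F. Brumley, N. Templier, *Large values of cusp forms on GL(n)*, Selecta Math. 26 (2020).

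[DK] W. Duke, E. Kowalski, *A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations*, Invent. Math. 139 (2000).

[DKV] J. Duistermaat, J. Kolk, V. Varadarajan, *Spectra of compact locally symmetric manifolds of negative curvature*, Invent. Math. 52 (1979).

[GK1] D. Goldfeld, A. Kontorovich, *On the determination of the Plancherel measure for Lebedev–Whittaker transforms on GL(n)*, Acta Arith. 155 (2012).

[GK2] D. Goldfeld, A. Kontorovich, *On the GL(3) Kuznetsov formula with applications to symmetry types of families of L-functions*, arXiv:1203.6667.

[GSW1] D. Goldfeld, E. Stade, M. Woodbury, *An orthogonality relation for GL(4,ℝ)*, Forum Math. Sigma 9 (2021).

[GSW2] D. Goldfeld, E. Stade, M. Woodbury, *An asymptotic orthogonality relation for GL(n,ℝ)*, Algebra Number Theory 19 (2025), 2185–2260.

[J] S. Jana, *Applications of analytic newvectors for GL(n)*, Math. Ann. 380 (2021).

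[JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981).

[Li] X. Li, *Upper bounds on L-functions at the edge of the critical strip*, Int. Math. Res. Not. (2010).

[LP] J. D. Lichtman, A. Pascadi, *Density theorems for GL(n) via Rankin–Selberg L-functions*, arXiv:2408.13682.

[LRS] W. Luo, Z. Rudnick, P. Sarnak, *On the generalized Ramanujan conjecture for GL(n)*, Proc. Sympos. Pure Math. 66, Part 2 (1999).

[LV] E. Lindenstrauss, A. Venkatesh, *Existence and Weyl's law for spherical cusp forms*, Geom. Funct. Anal. 17 (2007).

[MT] J. Matz, N. Templier, *Sato–Tate equidistribution for families of Hecke–Maass forms on SL(n,ℝ)/SO(n)*, Algebra Number Theory 15 (2021).

[N] E. Nelson, *Analytic vectors*, Ann. of Math. 70 (1959).

[PT] A. Pascadi, J. Thorner, *Large sieves for GL(n) and applications*, arXiv:2508.14888.

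[Sa] P. Sarnak, *Diophantine problems and linear groups*, Proc. ICM Kyoto (1990).

[St] E. Stade, *Archimedean L-factors on GL(n)×GL(n) and generalized Barnes integrals*, Israel J. Math. 127 (2002).

[TZ] J. Thorner, A. Zaman, *An unconditional GL(n) large sieve*, Adv. Math. 378 (2021).

[V] A. Venkatesh, *Large sieve inequalities for GL(n)-forms in the conductor aspect*, Adv. Math. 200 (2006).

[W] N. Wallach, *Real Reductive Groups II*, Academic Press, 1992.

[Z] F. Zhou, *Weighted Sato–Tate vertical distribution of the Satake parameter of Maass forms on PGL(N)*, Ramanujan J. 35 (2014); arXiv:1303.0889.
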